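\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\theoremstyle{plain}
\newtheorem{propn}{Proposition}[section]
\newtheorem{thm}[propn]{Theorem}
\newtheorem{lemma}[propn]{Lemma}
\newtheorem{fct}[propn]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[propn]{Definition}
\newtheorem{exo}[propn]{Example}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\spo}{\mathfrak{sp}(1)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\ad}{ad}
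\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[Parallel torsion and homogeneous structures]{Parallel torsion, homogeneous structures, and Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all Riemannian manifolds carrying a metric connection with parallel torsion, with no assumption on the type of the torsion or on the holonomy. Nearly K\"ahler $6$-manifolds and nearly parallel $G_2$-manifolds split off as direct factors. What remains is, locally, an explicit bundle with homogeneous fibres over a product of arbitrary Riemannian, K\"ahler, hyperk\"ahler and quaternion-K\"ahler manifolds. For complete, simply connected manifolds we give a global description.

In particular we classify the geometries with parallel skew-symmetric torsion in terms of naturally reductive spaces. We also show that every parallel torsion tensor is the torsion of an Ambrose--Singer space, and we find all connections with parallel torsion on compact Einstein manifolds of negative scalar curvature.
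\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By the theorem of Ambrose and Singer \cite{AS}, a complete, simply connected Riemannian manifold is homogeneous exactly when it carries a metric connection whose torsion and curvature are both parallel. Many special geometries satisfy only the first half of this condition. We call $(M,g,D)$ a \emph{geometry with parallel torsion} if $Dg=0$ and the torsion $T$ of $D$ satisfies $DT=0$. Nearly K\"ahler, Sasakian, $3$-Sasakian, Vaisman and nearly parallel $G_2$-manifolds all carry such connections.

Murphy and Nagy \cite{MN} classify Riemannian $3$-symmetric spaces by viewing them as quasi-K\"ahler manifolds whose Chern connection is Ambrose--Singer. They note that parallel torsion alone gives a larger class, which contains inhomogeneous twistor spaces. This raises a general question: how far can a geometry with parallel torsion be from a homogeneous space?

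The answer is known under various further assumptions. Nagy \cite{Na} found it for nearly K\"ahler manifolds, and Cleyton--Swann \cite{CS} for irreducible holonomy (see also \cite{MS1}). When $T$ is a $3$-form, Cleyton--Moroianu--Semmelmann \cite{CMS} constructed a local Riemannian submersion with naturally reductive fibres, and obtained a classification when it is a principal bundle. Moroianu--Schwahn developed this method in \cite{MS1} and treated closed $3$-forms in \cite{MS2}. Moroianu--Pilca \cite{MP} dealt with twistor-free torsion, where warped products appear. Ni \cite{Ni} found a normal form for Hermitian manifolds with parallel Chern torsion, involving warpings and extensions of hyperk\"ahler manifolds. To our knowledge the general problem has remained open, even for $3$-forms.

The difficulty is that de Rham's theorem fails. The twistor space of a quaternion-K\"ahler manifold has a connection with parallel torsion and reducible holonomy, yet it is not a product. The same holds for $dt^2+e^{2t}g_B$, with $g_B$ \emph{any} Riemannian metric. We show that all examples are obtained by combining a short list of such constructions.

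\subsection{The main result}
Our building blocks are manifolds $S$ that are locally principal bundles over a Riemannian manifold $B$, of one of four kinds:
\begin{itemize}
\item $B$ is arbitrary and $S=B$;
\item $B$ is K\"ahler, and either $S=B$ or $S$ is Sasakian;
\item $B$ is hyperk\"ahler and $S$ is an $\R^d$-bundle, $0\le d\le3$, whose curvature is a constant combination of the K\"ahler forms;
\item $B$ is quaternion-K\"ahler with non-zero scalar curvature and $S$ is its natural $Sp(1)$-bundle.
\end{itemize}
Let $F=G/K$ be a homogeneous space with an Ambrose--Singer connection, and let the structure groups $Z_i$ of blocks $S_1,\dots,S_r$ be realised as normal subgroups of $G$. Under two algebraic conditions, \eqref{d1} and \eqref{d2} below, the quotient
\begin{equation}\label{quot}
(S_1\times\dots\times S_r\times F)/(Z_1\times\dots\times Z_r)
\end{equation}
carries explicit geometries with parallel torsion. We call these \emph{standard spaces}; see Definition \ref{std}. Locally they fibre over $B_1\times\dots\times B_r$ with fibre $F$, and the metric of each $B_i$ is warped by a character of $G$.

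\begin{thm}\label{t1}
Every complete, simply connected geometry with parallel torsion is a product whose factors are
\begin{itemize}
\item[(i)] strict nearly K\"ahler $6$-manifolds, with their canonical connections;
\item[(ii)] nearly parallel $G_2$-manifolds, with their canonical connections;
\item[(iii)] one standard space.
\end{itemize}
Conversely, all such products have parallel torsion. Without completeness and simple connectivity, the same description holds locally around every point.
\end{thm}

\begin{rem}
The case $r=0$ of (iii) consists of the Ambrose--Singer spaces. These include all Lie groups with left-invariant metrics and cannot be listed. As in the theorems of de Rham and Berger, the manifolds $B_i$ are not classified either. They can be chosen freely within their kind.
\end{rem}

The proof starts from an observation of Cleyton--Swann \cite{CS}: the curvature of $D$ is a constant plus a tensor with the symmetries of a Riemann tensor. We apply this to the full stabiliser of $T$. The variable part of the curvature then generates ideals, each acting on a single summand of the tangent space. Since $T$ has only three indices, it cannot link two of these summands. It links each of them to the remaining directions only through $\R$, $\C$ or $\HH$. The resulting structure equations are integrated by commuting flows.

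\subsection{Skew-symmetric torsion}
When $T$ is a $3$-form, the algebraic conditions can be solved completely. Let $G/K$ be an almost effective naturally reductive space, with decomposition $\g=\kk\oplus\m$. In Section \ref{skew} we attach a real number $\nu(\rho)$ to each epimorphism $\rho:\g\to\spo$ with $\rho(\m)\neq0$. A \emph{$3$-Sasakian block} is a block of the last two kinds with three-dimensional fibres. It has a constant $\nu$, proportional to the scalar curvature of its base. Up to normalisation, these blocks are the $3$-$(\alpha,\delta)$-Sasaki manifolds of \cite{AD}.

\begin{thm}\label{t2}
Every complete, simply connected geometry with parallel skew-symmetric torsion is a product whose factors are
\begin{itemize}
\item[(i)] manifolds whose torsion, possibly zero, is parallel for the Levi-Civita connection and satisfies the Jacobi identity;
\item[(ii)] strict nearly K\"ahler $6$-manifolds and nearly parallel $G_2$-manifolds;
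\item[(iii)] one standard space, built from an almost effective naturally reductive space $G/K$ together with
\begin{itemize}
\item[(a)] a finite list of non-zero central elements of $\g$, and a Sasakian manifold for each;
\item[(b)] a finite list of epimorphisms $\rho_i:\g\to\spo$ with $\rho_i(\m)\ne0$, and a $3$-Sasakian block with constant $\nu(\rho_i)$ for each.
\end{itemize}
Two members of the list in {\rm (b)} can have the same kernel only if their constants vanish.
\end{itemize}
Conversely, any such choice defines a geometry with parallel skew-symmetric torsion, locally and also globally whenever \eqref{quot} is a smooth quotient. The local form of the classification holds as well.
\end{thm}

The factors in (i) are studied in \cite{AFF,MS2}. For the structure of naturally reductive spaces see \cite{Ko,St}.

\subsection{Homogeneous models and Einstein metrics}
Parallel torsion was studied in \cite{CS} as a source of Einstein metrics. Our results reduce the algebraic side of this search to the homogeneous case. There we can use the solution of the Alekseevskii conjecture by B\"ohm--Lafuente \cite{BL}.

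\begin{thm}\label{t3}
Let $(M,g,D)$ be a geometry with parallel torsion.
\begin{itemize}
\item[(i)] There is a locally homogeneous space with an Ambrose--Singer connection whose torsion at a point is isometric to that of $D$. If $g$ is Einstein, this space can be chosen Einstein with the same constant.
\item[(ii)] Suppose that $M$ is compact and $g$ is Einstein with negative scalar curvature. On the universal cover, $T$ is then a linear combination of the Cartan $3$-forms of the de Rham factors of the form $U^{\C}/U$, with $U$ compact and simple. In particular $T=0$ if there is no such factor.
\end{itemize}
\end{thm}

\subsection{Organization of the paper}
Standard spaces are constructed in Section \ref{cons}. Section \ref{alg} analyses the torsion tensor at a point. Theorems \ref{t1}, \ref{t2} and \ref{t3} are proved in Sections \ref{main}, \ref{skew} and \ref{ein} respectively.

\subsection{Notations and conventions}
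Manifolds are connected. We set $T(X,Y)=D_XY-D_YX-[X,Y]$ and $R(X,Y)=[D_X,D_Y]-D_{[X,Y]}$.

Let $V$ be a Euclidean space. The \emph{contorsion} of $\tau\in\Lambda^2V^*\otimes V$ is the unique $\eta:V\to\so(V)$ with $\tau(x,y)=\eta_xy-\eta_yx$. Thus $D=\nabla^g+\eta$ when $\tau=T$. Uniqueness rests on the \emph{braid lemma}: a $3$-tensor that is symmetric in its first two arguments and skew in its last two is zero.

For a subalgebra $\fb\subseteq\so(V)$, we let $\K(\fb)$ be the space of $R\in\Lambda^2V^*\otimes\fb$ with $\mathfrak{S}R(x,y)z=0$, where $\mathfrak S$ is the cyclic sum. Its elements are symmetric in pairs. If $b$ is a skew bilinear map on $V$ and $\theta$ is a $V$-valued $1$-form, then $b(\theta)$ is the $2$-form $b(\theta\,\cdot,\theta\,\cdot)$. Likewise $\frac12[\varphi,\varphi]=[\varphi\,\cdot,\varphi\,\cdot]$.

\section{Standard spaces}\label{cons}

\subsection{Algebraic data}
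Let $\F_i$ be one of $\R,\C,\HH$, and let $(I_a)$ denote an orthonormal basis of $\IM\F_i$. When $\F_i=\C$ we write $J_i$ for the imaginary unit. Put $\fa_i=\HH$ if $\F_i=\HH$, and $\fa_i=\R$ otherwise. We view $\fa_i$ as a Lie algebra under the commutator.

\begin{defn}\label{datum}
A \emph{coupling datum} consists of
\begin{itemize}
\item[(i)] a Lie algebra $\g=\kk\oplus\m$ with $[\kk,\kk]\subseteq\kk$ and $[\kk,\m]\subseteq\m$, and a $\kk$-invariant inner product on $\m$;
\item[(ii)] for $1\le i\le r$, an algebra $\F_i$, a Lie algebra morphism $\rho_i:\g\to\fa_i$ whose real part $\lambda_i$ vanishes on $\kk$, and a linear map $\zeta_i:\IM\F_i\to\g$.
\end{itemize}
For $X\in\g$ and $I\in\IM\F_i$ we require
\begin{gather}
[X,\zeta_i(I)]=\zeta_i\bigl(2\lambda_i(X)I+[\rho_i(X),I]\bigr),\label{d1}\\
\rho_i(\zeta_i(I))=\nu_iI,\qquad \rho_j\circ\zeta_i=0\quad(j\ne i),\label{d2}
\end{gather}
where $\nu_i\in\R$ is zero unless $\F_i=\HH$.
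\end{defn}

The subspaces $\z_i=\zeta_i(\IM\F_i)$ are then pairwise commuting ideals of $\g$. The ideal $\z_i$ is abelian if $\nu_i=0$, and isomorphic to $\spo$ otherwise. On any non-zero Euclidean $\F_i$-module we put
\begin{equation}\label{xi}
\xi_i(y,z)=\sum_a\langle I_ay,z\rangle\,\zeta_i(I_a).
\end{equation}
Condition \eqref{d1} is equivalent to
\begin{equation}\label{equiv}
[X,\xi_i(y,z)]=\xi_i(\rho_i(X)y,z)+\xi_i(y,\rho_i(X)z).
\end{equation}

\subsection{Blocks}
\begin{defn}\label{block}
A \emph{block} of index $i$ is a manifold $S_i$ equipped with a bundle $E_i$ of Euclidean $\F_i$-modules, a metric $\F_i$-linear connection $\nabla^i$ on $E_i$, and an isomorphism $(\theta_i,\sigma_i):TS_i\to E_i\oplus\z_i$, such that
\begin{equation}\label{bl}
d^{\nabla^i}\theta_i+\rho_i(\sigma_i)\wedge\theta_i=0,\qquad d\sigma_i+\tfrac12[\sigma_i,\sigma_i]=\xi_i(\theta_i).
\end{equation}
It is \emph{complete} if the metric $|\theta_i|^2+|\sigma_i|^2$ is complete.
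\end{defn}

The following lemma will be used to pass to quotients. A form is \emph{horizontal} if it vanishes whenever one argument is tangent to a fibre.

\begin{lemma}\label{desc}
Let $\pi:Y\to M$ be a surjective submersion with connected fibres. Let $\E\to Y$ be a Euclidean bundle with a metric connection $\nabla$, and let $\vartheta:TY\to\E$ be surjective with kernel $\ker d\pi$. Suppose that $d^\nabla\vartheta$ and the curvature of $\nabla$ are horizontal. Then $\vartheta$ identifies $(\E,\nabla)$ with the pull-back of a metric and a metric connection on $TM$, whose torsion pulls back to $d^\nabla\vartheta$.
\end{lemma}
\begin{proof}
For a vector field $X$ on $M$ with lift $\tilde X$, put $s_X=\vartheta(\tilde X)$. If $U$ is vertical then so is $[U,\tilde X]$, hence $\nabla_Us_X=d^\nabla\vartheta(U,\tilde X)=0$. The sections $s_X$ are therefore exactly those which are parallel along the fibres, and the metric descends. Since the curvature is horizontal, $\nabla_U\nabla_{\tilde X'}s_X=0$ as well. So $\nabla_{\tilde X'}s_X=s_{D_{X'}X}$ defines the required connection $D$.
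\end{proof}

We now identify the blocks. By \eqref{bl}, the vector fields with $\theta_i=0$ and $\sigma_i$ constant define a locally free action of $\z_i$. Let $B_i$ be a local leaf space. The connection $\nabla^i+\rho_i(\sigma_i)$ is metric, and $\theta_i$ is closed for it. Its curvature $\Theta$ thus satisfies $\Theta\wedge\theta_i=0$, and is horizontal by the braid lemma. By Lemma \ref{desc}, this connection is the pull-back of the Levi-Civita connection of a metric $g_i$ on $B_i$.

If $\nu_i=0$, the $\F_i$-structure is parallel. Then $B_i$ is Riemannian, K\"ahler or hyperk\"ahler, and $\sigma_i$ is an abelian connection with curvature \eqref{xi}.

If $\nu_i\neq0$, the span of the $I_a$ is a parallel subbundle, and the $\spo$-part of the curvature is $\nu_i\sum_a\langle I_a\cdot,\cdot\rangle I_a$. Then $B_i$ is quaternion-K\"ahler, which in dimension $4$ means Einstein and anti-self-dual. The block is locally the bundle of frames $(I_1,I_2,I_3)$.

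Conversely, every manifold $B_i$ of these kinds, suitably scaled in the last case, has a block over a neighbourhood of each point. This follows from the Poincar\'e lemma in the abelian case, and from the curvature identity for quaternion-K\"ahler manifolds \cite[Chapter 14]{Be} in the other. So Definition \ref{block} gives exactly the list in the introduction.

\subsection{The construction}
Fix a coupling datum and complete blocks $S_1,\dots,S_r$, with product $S$. Let $G$ be the simply connected group with Lie algebra $\g$. Let $K$ and $Z_i$ be the connected subgroups corresponding to $\kk$ and $\z_i$. We assume that $K$ is closed and put $F=G/K$. The morphism $G\to\fa_i\setminus\{0\}$ integrating $\rho_i$ is again denoted by $\rho_i$.

Each $Z_i$ is simply connected and acts on $S_i$ on the right. The group $Z=\prod Z_i$ acts on $S\times G$ by
\[
z\cdot(s,q)=(s_1z_1^{-1},\dots,s_rz_r^{-1},\,z_1\cdots z_r\,q),
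\]
and this commutes with right multiplication by $K$. We say that $M=(S\times F)/Z$ is a \emph{smooth quotient} if the orbits are the fibres of a submersion onto a manifold.

On $S\times G$ define
\begin{equation}\label{forms}
\varphi=\Ad(q^{-1})\sum_i\sigma_i+q^{-1}dq,\qquad \hat\theta_i=\rho_i(q)^{-1}\theta_i .
\end{equation}
Let $\E=\m\oplus E_1\oplus\dots\oplus E_r$ and $\vartheta=\varphi_\m+\sum\hat\theta_i$. Equip $\E$ with the metric connection
\begin{equation}\label{conn}
\nabla=(d+\ad\varphi_\kk)\oplus\bigoplus_i\bigl(\nabla^i+\rho_i(\varphi_\kk)\bigr).
\end{equation}

\begin{propn}\label{constr}
Suppose that $M$ is a smooth quotient.
\begin{itemize}
\item[(i)] $(\E,\nabla,\vartheta)$ descends to a geometry $(M,g,D^\circ)$ with parallel torsion. For $x,x'\in\m$ and $y,z\in E_i$, the non-zero components of the torsion are
\begin{equation}\label{tor}
T^\circ(x,x')=-[x,x']_\m,\qquad T^\circ(x,y)=-\rho_i(x)y,\qquad T^\circ(y,z)=\xi_i(y,z)_\m .
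\end{equation}
\item[(ii)] The metric $g=|\varphi_\m|^2+\sum_i|\rho_i(q)|^{-2}g_i$ is complete.
\item[(iii)] When $\F_i=\C$, choose a $K$-invariant $a_i\in\m^*$. When $\F_i=\R$, choose a parallel $3$-form $c_i:E_i\to\so(E_i)$ satisfying the Jacobi identity. Put $\beta=\sum a_i\otimes J_i+\sum c_i$. Then $D=D^\circ+\beta$ is metric and has parallel torsion.
\end{itemize}
\end{propn}
\begin{proof}
(i) The ideals $\z_i$ commute, and $\rho_i(\sigma_j)=0$ for $j\neq i$. Hence \eqref{equiv} and \eqref{bl} give
\[
d\varphi+\tfrac12[\varphi,\varphi]=\sum_i\xi_i(\hat\theta_i),\qquad d^{\nabla^i}\hat\theta_i+\rho_i(\varphi)\wedge\hat\theta_i=0 .
\]
It follows that $d^\nabla\vartheta=T^\circ(\vartheta)$. The curvature of $\nabla$ is $\ad\Omega$ on $\m$ and $R^{\nabla^i}+\rho_i(\Omega)$ on $E_i$, where
\[
\Omega=-\tfrac12[\varphi_\m,\varphi_\m]_\kk+\sum_i\xi_i(\hat\theta_i)_\kk .
\]
All these forms are horizontal with respect to $\ker\vartheta$. The generators of $Z\times K$ lie in $\ker\vartheta$, and they span it by a dimension count. So Lemma \ref{desc} applies.

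The tensor $T^\circ$ is parallel for $d\oplus\bigoplus\nabla^i$. By \eqref{equiv}, and since the $\rho_i$ are morphisms, it is also invariant under $\kk$ acting through $\ad\oplus\bigoplus\rho_i$. It is therefore $\nabla$-parallel.

(ii) Lift a curve of finite length in $M$ to $S\times G$, subject to $\sigma_i=0$ and $\varphi_\kk=0$. The $G$-component has finite length for a left-invariant metric, so it stays in a compact set. The $S_i$-components then have finite length too. Hence the lift exists for all time and converges, and so does the curve.

(iii) The tensor $\beta$ is $D^\circ$-parallel, and each endomorphism $\beta_v$ annihilates both $\beta$ and $T^\circ$. So both tensors are $D$-parallel, and so is $T(v,w)=T^\circ(v,w)+\beta_vw-\beta_wv$.
\end{proof}

\begin{defn}\label{std}
The geometries $(M,g,D)$ in Proposition \ref{constr} are the \emph{standard spaces}.
\end{defn}

For an arbitrary coupling datum and arbitrary blocks, the proofs of (i) and (iii) apply on a local leaf space of $\ker\vartheta$. This defines the \emph{local} standard spaces. They require neither completeness nor closedness of $K$, and there is no condition on the quotient.

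\begin{exo}
Take $r=1$.
\begin{itemize}
\item[(i)] Let $G=\R$. The choice $\F_1=\C$, $\rho_1=0$, $\zeta_1\ne0$ gives Sasakian manifolds. The choice $\F_1=\R$, $\rho_1\neq0$ gives the metrics $dt^2+e^{2t}g_B$.
\item[(ii)] Let $G=Sp(1)$, $\rho_1=\mathrm{id}$ and $\zeta_1=\nu\,\mathrm{id}$ with $\nu\ne0$. Taking $K=U(1)$ gives the twistor spaces of quaternion-K\"ahler manifolds.
\item[(iii)] Let $G=\IM\HH\rtimes\HH^*$, where $q\cdot I=qI\bar q$, and let $K=Sp(1)$. Let $\rho_1$ be the projection and $\zeta_1$ the inclusion. This gives warped bundles of real hyperbolic $4$-spaces over hyperk\"ahler manifolds.
\end{itemize}
\end{exo}

\section{Splitting the torsion tensor}\label{alg}

Let $(M,g,D)$ be a simply connected geometry with parallel torsion. Let $V$ be the tangent space at a point and $\tau$ the torsion there. Let $H$ be the identity component of the stabiliser of $\tau$ in $O(V)$, with Lie algebra $\h$. This compact group contains the holonomy group, so $D$ reduces to a principal $H$-bundle $P\to M$. The soldering form $\theta$ and the connection form $\varpi$ satisfy
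\begin{equation}\label{se}
d\theta+\varpi\wedge\theta=\tau(\theta),\qquad d\varpi+\varpi\wedge\varpi=R(\theta),
\end{equation}
where $R:P\to\Lambda^2V^*\otimes\h$ is equivariant. The first Bianchi identity is
\begin{equation}\label{B}
\mathfrak S\,R(x,y)z=\mathfrak S\,\tau(\tau(x,y),z).
\end{equation}
Its right-hand side is constant. Let $\bar R$ be the average of $R$ over one fibre of $P$. Then, as in \cite{CS},
\begin{equation}\label{av}
\bar R\ \text{is $H$-invariant, and}\quad R(u)-\bar R\in\K(\h)\quad\text{for all }u\in P .
\end{equation}

\subsection{General observations}
\begin{lemma}\label{dec}
There are an orthogonal $H$-invariant splitting $V=V_0\oplus V_1\oplus\dots\oplus V_r$ and an orthogonal splitting into ideals $\h=\kk\oplus\h_1\oplus\dots\oplus\h_r$ with the following properties, where $i,j\geq1$.
\begin{itemize}
\item[(i)] The algebra $\h_i=\h\cap\so(V_i)$ is irreducible on $V_i$, with $\K(\h_i)\neq0$, and $\K(\h)=\bigoplus\K(\h_i)$.
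\item[(ii)] Let $\F_i\in\{\R,\C,\HH\}$ be the commutant of $\h_i$ in $\mathrm{End}(V_i)$. We have $\tau(V_0,V_0)\subseteq V_0$, and $\tau(V_i,V_j)=0$ for $i\ne j$. For $x\in V_0$ and $y,z\in V_i$,
\[
\tau(x,y)=A_i(x)y,\qquad \tau(y,z)=\tau_i(y,z)+\sum_a\langle I_ay,z\rangle\,x_{i,a},
\]
where $A_i(x)\in\F_i$, $\tau_i\in\Lambda^2V_i^*\otimes V_i$ and $x_{i,a}\in V_0$.
\item[(iii)] The algebra $\kk$ acts faithfully on $V_0$, and acts on $V_i$ through $\IM\F_i$.
\item[(iv)] If $\F_i=\C$ and $\tau_i=0$, then $J_i\in\h_i$ and $\kk V_i=0$. If $\F_i=\HH$, then $\IM\F_i\perp\h_i$, and no non-zero element of $\IM\F_i$ annihilates $\tau$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The values of the elements of $\K(\h)$ span an ideal $\fb\subseteq\h$. Let $V_0$ be its fixed space, and split $V_0^\perp$ into irreducible $\fb$-modules $V_i$. Let $R\in\K(\h)$. Symmetry in pairs gives $R(V_0,V)=0$, and $R(V_i,V_j)=0$ for $i\neq j$. The Bianchi identity then gives $R(V_i,V_i)V_j=0$.

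So $\fb$ is the sum of the ideals $\fb\cap\so(V_i)$. The $\fb$-modules $V_i$ are therefore pairwise inequivalent, hence invariant under the connected group $H$. This proves (i), with $\kk$ the orthogonal complement of $\bigoplus\h_i$.

(ii) View $\tau$ as an element of $V^{\otimes3}$. The algebra $\h_i$ has no fixed vector in $V_i$ and acts trivially on $V_i^\perp$. So no non-zero component of $\tau$ has exactly one index in $V_i$. The only possible components are thus of type $V_0V_0V_0$, $V_0V_iV_i$ (in some order) and $V_iV_iV_i$. Those of the second type are given by elements of the commutant.

(iii) The ideal $\kk$ commutes with $\h_i$, so it acts on $V_i$ by skew elements of $\F_i$. Suppose that $A\in\kk$ vanishes on $V_0$. By (ii), each $A|_{V_i}$ annihilates $\tau$ separately. Then $A\in\bigoplus\h_i$, so $A=0$.

(iv) In the complex case, $J_i$ annihilates $\tau$ by (ii). So $J_i\in\h_i$, and $\kk\perp J_i$ gives $\kk V_i=0$. In the quaternionic case, $\h_i$ commutes with $\IM\HH=[\IM\HH,\IM\HH]$ and is therefore orthogonal to it. An element of $\IM\F_i$ annihilating $\tau$ would lie in $\h_i$, so it is zero.
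\end{proof}

\subsection{The cubic components}
We use the following classical results.

\begin{fct}\label{class}
Let $U\subseteq SO(V)$ be compact and connected, with Lie algebra $\mathfrak u$.
\begin{itemize}
\item[(i)] A $U$-invariant element of $\K(\mathfrak u)$ is the curvature tensor of a symmetric space. It therefore vanishes if it is Ricci-flat.
\item[(ii)] If $U$ is irreducible and not transitive on the unit sphere, then every element of $\K(\mathfrak u)$ is $U$-invariant {\rm (Simons \cite{Si})}.
\item[(iii)] If $U$ is transitive on the unit sphere, then it is one of $SO(n)$, $U(m)$, $SU(m)$, $Sp(m)$, $Sp(m)U(1)$, $Sp(m)Sp(1)$, $G_2$, $Spin(7)$, $Spin(9)$, in its usual representation {\rm (see \cite[Chapter 7]{Be})}.
\end{itemize}
\end{fct}

The next lemma is an algebraic form of the Weitzenb\"ock formula for $2$-forms.

\begin{lemma}\label{cas}
Let $\fb\subseteq\so(V)$. Suppose that some $R\in\K(\fb)$ has Ricci tensor $\mu\,\mathrm{id}$ with $\mu\neq0$. Let $\eta:V\to\so(V)$ be $\fb$-equivariant.
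\begin{itemize}
\item[(i)] The map $\eta$ takes values in $\fb$.
\item[(ii)] If $\fb$ is irreducible and $\eta\neq0$, then $\eta$ is a $3$-form defining a simple Lie bracket on $V$, and $\fb$ is its adjoint algebra.
\end{itemize}
\end{lemma}
\begin{proof}
(i) By symmetry in pairs, we can write $R(x,y)=-\sum r_\alpha\langle A_\alpha x,y\rangle A_\alpha$ with $A_\alpha\in\fb$ and $r_\alpha\in\R$. Then $\sum r_\alpha A_\alpha^2=-\mu\,\mathrm{id}$. Equivariance gives
\[
-\mu\,\eta_x=\sum r_\alpha[A_\alpha,[A_\alpha,\eta_x]]=-2\mu\,\eta_x-2\sum r_\alpha A_\alpha\eta_xA_\alpha .
\]
Let $C\in\so(V)$ and let $(e_k)$ be an orthonormal basis. Summing the Bianchi identity for the triples $(e_k,Ce_k,\cdot)$ gives
\[
2\sum r_\alpha A_\alpha CA_\alpha=\sum_kR(e_k,Ce_k)\in\fb .
\]
Taking $C=\eta_x$ shows that $\mu\,\eta_x\in\fb$.

(ii) The map $\eta$ is injective. By (i) and equivariance, $\eta_{\eta_xy}=[\eta_x,\eta_y]$. So $\eta_xy$ is a Lie bracket, and $\eta$ identifies $V$ with a simple ideal of $\fb$. The algebra $\fb$ acts by derivations of this bracket, and these are inner.
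\end{proof}

\begin{propn}\label{cubic}
If $\tau_i\ne0$, then one of the following holds.
\begin{itemize}
\item[(i)] $\F_i=\R$, and the contorsion $c_i$ of $\tau_i$ is a $3$-form with values in $\h_i$ satisfying the Jacobi identity.
\item[(ii)] $(\h_i,V_i)$ is $(\mathfrak{su}(3),\R^6)$ or $(\g_2,\R^7)$, and $\tau_i$ is a $3$-form. Moreover $A_i=0$ and $x_{i,a}=0$.
\end{itemize}
\end{propn}
\begin{proof}
Let $H_i$ be the compact connected group with Lie algebra $\h_i$. Suppose that some element of $\K(\h_i)$ has non-zero scalar curvature. Its $H_i$-average is Einstein, by irreducibility. Lemma \ref{cas} then gives (i), since the adjoint representation of a compact simple Lie algebra has commutant $\R$.

Otherwise, by Fact \ref{class}(i), no non-zero element of $\K(\h_i)$ is invariant. So $H_i$ is transitive on the sphere, and it is not $SO(V_i)$. It does not contain $-1$, because $\tau_i\neq0$. This leaves $G_2$, and $SU(m)$ with $m$ odd. The centre of $SU(m)$ acts on $V_i^{\otimes3}\otimes\C$ with weights $\pm1,\pm3$, so $m=3$. For $SU(3)$, the invariant $3$-tensors are the real parts of the complex volume forms. For $G_2$, they are the multiples of the defining $3$-form.

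Let $x\in V_0$ and $y,z,w\in V_i$. The $\h_i$-module $V_i$ does not occur in $\h$, so $R(x,y)=\bar R(x,y)=0$. The $V_i$-component of \eqref{B} now reads
\[
\tau_i(A_i(x)y,z)+\tau_i(y,A_i(x)z)-A_i(x)\tau_i(y,z)=0 .
\]
Write $A_i(x)=s+tJ_i$, with $t=0$ for $G_2$. The left-hand side is $(s-3tJ_i)\tau_i(y,z)$, so $A_i=0$.

For $G_2$ there are no vectors $x_{i,a}$. For $SU(3)$, the $V_0$-component of \eqref{B} on $(y,z,w)$ is $3\langle J_i\tau_i(y,z),w\rangle x_{i,1}=0$. Hence $x_{i,1}=0$.
\end{proof}

\begin{rem}\label{split}
Suppose that $A_i=0$ and all $x_{i,a}=0$. Then $\tau=\tau_i+\tau'$ with $\tau'$ supported on $V_i^\perp$, and the contorsion splits in the same way. The distribution given by $V_i$ is thus parallel for $\nabla^g$, and each summand of $T$ is $\nabla^g$-parallel along the other factor. So the geometry is locally a product. By de Rham's theorem it is globally a product if $M$ is complete. The stabiliser of $\tau'$ is the complement of $\h_i$ in $\h$, so the splitting of Lemma \ref{dec} for the second factor is obtained by deleting $V_i$.

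In case (ii) of Proposition \ref{cubic}, the first factor has an $SU(3)$- or $G_2$-structure that is parallel for $\nabla^g+\frac12\tau_i$. Given the form of $\tau_i$, this says precisely that the structure is strict nearly K\"ahler or nearly parallel, and that $D$ is its canonical connection. Conversely, these connections always have parallel torsion; see \cite{CS}.
\end{rem}

\section{The structure equations and the proof of Theorem \ref{t1}}\label{main}

By Remark \ref{split}, we may assume that case (ii) of Proposition \ref{cubic} does not occur. We must show that $M$ is a standard space.

\subsection{The coupling datum}
When $\F_i=\C$, write $a_i(x)J_i$ for the imaginary part of $A_i(x)$. When $\tau_i\neq0$, let $c_i$ be its contorsion. The tensor
\[
\beta=\sum a_i\otimes J_i+\sum c_i
\]
is $H$-invariant. It takes values in $\h$, by Lemma \ref{dec}(iv) and Proposition \ref{cubic}. So $D^\circ=D-\beta$ is another connection on $P$, with constant $H$-invariant torsion $\tau^\circ$. For this torsion all cubic components $\tau_i^\circ$ vanish, and $A_i^\circ$ takes values in $\fa_i$. From now on $\varpi$, $R$ and $\bar R$ refer to $D^\circ$, so \eqref{se}--\eqref{av} hold with $\tau^\circ$ in place of $\tau$.

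Write $\theta=\theta_0+\sum\theta_i$ and $\varpi=\kappa+\sum\gamma_i$ according to Lemma \ref{dec}. Put $\m=V_0$, $\g=\kk\oplus\m$ and $\varphi=\kappa+\theta_0$. The $\kk$-component $R_\kk$ of $R$ is constant, by \eqref{av}. For $A,A'\in\kk$, $x,x'\in\m$ and $y,z\in V_i$ define
\begin{gather*}
[A+x,A'+x']=[A,A']+Ax'-A'x-\tau^\circ(x,x')-R_\kk(x,x'),\\
\rho_i(A+x)=A|_{V_i}-A_i^\circ(x)\in\fa_i,\qquad \xi_i(y,z)=\tau^\circ(y,z)+R_\kk(y,z)\in\g .
\end{gather*}
The form $\xi_i$ is $\h_i$-invariant, so it is given by \eqref{xi} for a unique $\zeta_i$. For $U\in\h\oplus V$, let $U^*$ be the vector field on $P$ on which the coframe $\varpi+\theta$ takes the constant value $U$.

\begin{propn}\label{eqs}
The following hold.
\begin{itemize}
\item[(i)] There are functions $W_i:P\to\Lambda^2V_i^*\otimes\h_i$ such that
\begin{align}
d\varphi+\tfrac12[\varphi,\varphi]&=\sum_i\xi_i(\theta_i),\label{e1}\\
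d\theta_i+(\gamma_i+\rho_i(\varphi))\wedge\theta_i&=0,\label{e2}\\
d\gamma_i+\gamma_i\wedge\gamma_i&=W_i(\theta_i).\label{e3}
\end{align}
The tensors $R_i=W_i+\rho_i\circ\xi_i$ satisfy $\mathfrak SR_i(y,z)w=0$.
\item[(ii)] The data $(\g=\kk\oplus\m,\F_i,\rho_i,\zeta_i)$ form a coupling datum.
\end{itemize}
\end{propn}
\begin{proof}
\emph{Step 1: The mixed curvature terms vanish.}
On two different summands of $V$, the curvature $R$ agrees with the invariant tensor $\bar R$. Let $y\in V_i$ with $i\ge1$, and let $v\perp V_i$. The map $y\mapsto\bar R(v,y)$ is $\h_i$-equivariant, so it takes values in $\h_i$. Exchanging the two arguments gives $R(V_i,V_j)=0$ for distinct $i,j\geq1$.

For $x\in V_0$ and $y,z\in V_i$, the $V_i$-component of \eqref{B} is $R(x,y)z=R(x,z)y$, because $\tau_i^\circ=0$. The braid lemma gives $R(V_0,V_i)=0$. Equations \eqref{e1} and \eqref{e2} are now just components of \eqref{se}.

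\emph{Step 2: Proof of {\rm (i)}.}
Let $\Theta_i$ be the curvature of $\gamma_i+\rho_i(\varphi)$. Since $\h_i$ commutes with $\fa_i$, equation \eqref{e1} gives
\[
\Theta_i=R_{\h_i}(\theta)+\Bigl(\sum_j\rho_i\xi_j(\theta_j)+\rho_i(\varphi)\wedge\rho_i(\varphi)-\tfrac12\rho_i[\varphi,\varphi]\Bigr).
\]
The two terms take values in $\h_i$ and $\fa_i$ respectively, and $\h_i\cap\fa_i=0$. Differentiating \eqref{e2} gives $\Theta_i\wedge\theta_i=0$. So both terms vanish on any pair of vectors in $\ker\theta_i$.

For the first term, together with Step 1, this gives \eqref{e3}. For the second, it says that $\rho_i$ preserves brackets and that $\rho_i\circ\zeta_j=0$ for $j\neq i$. Thus $\Theta_i=R_i(\theta_i)$, and the rest of $\Theta_i\wedge\theta_i=0$ is the Bianchi identity for $R_i$.

\emph{Step 3: The brackets.}
Let $X,X'\in\g$, $y,z\in V_i$ and $A,A'\in\h_i$. Equations \eqref{e1}--\eqref{e3} give
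\begin{equation}\label{br}
\begin{gathered}
{[X^*,X'^*]}=[X,X']^*,\qquad [X^*,y^*]=(\rho_i(X)y)^*,\qquad [X^*,A^*]=0,\\
[A^*,A'^*]=[A,A']^*,\qquad [A^*,y^*]=(Ay)^*,\\
[y^*,z^*]=-\xi_i(y,z)^*-W_i(y,z)^* .
\end{gathered}
\end{equation}
Moreover $(V_i\oplus\h_i)^*$ commutes with $(V_j\oplus\h_j)^*$ for $i\ne j$.

The first relation shows that $\g$ is a Lie algebra. The $\g$-component of the Jacobi identity for $X^*,y^*,z^*$ is \eqref{equiv}, which proves \eqref{d1}. Clearly $\lambda_i(\kk)=0$.

\emph{Step 4: The map $\rho_i\circ\zeta_i$.}
We first show that $\lambda_i\circ\zeta_i=0$. We may assume that $\lambda_i(X)\ne0$ for some $X$. Then $2\lambda_i(X)+\ad\rho_i(X)$ is invertible on $\IM\F_i$. So \eqref{d1} gives $\z_i\subseteq[\g,\g]\subseteq\ker\lambda_i$. This completes the proof of \eqref{d2} unless $\F_i=\HH$.

Let $\F_i=\HH$. Now $R_i$ takes values in $\so(V_i)$, so it is symmetric in pairs. Since $\h_i\perp\IM\HH$, it follows that $\rho_i\circ\zeta_i$ is a symmetric endomorphism of $\IM\HH$. Choose an orthonormal eigenbasis with $I_1I_2=I_3$, and let $s_1,s_2,s_3$ be the eigenvalues. By \eqref{d1},
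\[
2s_1\zeta_i(I_3)=[\zeta_i(I_1),\zeta_i(I_2)]=-[\zeta_i(I_2),\zeta_i(I_1)]=2s_2\zeta_i(I_3),
\]
and similarly after cyclic permutation.

Suppose that the eigenvalues are not all equal. We may then assume that $s_1\notin\{s_2,s_3\}$. It follows that $\zeta_i(I_2)=\zeta_i(I_3)=0$, so $s_2=s_3=0$ and $\zeta_i(I_1)\ne0$. By \eqref{d1}, the kernel of $\zeta_i$ is invariant under $\ad\rho_i(\g)$. Hence $\rho_i(\g)\subseteq\R\oplus\R I_1$. But then $I_1$ annihilates $\tau^\circ$. It also annihilates $\beta$, which does not involve $V_i$. So it annihilates $\tau$, contradicting Lemma \ref{dec}(iv). This proves \eqref{d2}.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
The converse statement follows from Proposition \ref{constr} and Remark \ref{split}. For the direct statement, assume first that $M$ is complete. Then the metric $|\theta|^2+|\varpi|^2$ on $P$ is complete, and so is every vector field $U^*$.

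\emph{Step 1: The fibre.}
Let $G$ be the simply connected group with Lie algebra $\g$. By \eqref{br}, the fields $X^*$ integrate to a right action of $G$ on $P$. This action commutes with each $H_i$, and $q\in G$ satisfies
\begin{equation}\label{act}
q_*X^*=(\Ad(q^{-1})X)^*,\qquad q_*y^*=(\rho_i(q)^{-1}y)^*\quad(y\in V_i).
\end{equation}
Fix $u_0\in P$. The map $G\to M$ sending $q$ to the projection of $u_0q$ has constant rank. The components of its fibres are the cosets of the connected subgroup $K$ with Lie algebra $\kk$. So $K$ is closed, and we put $F=G/K$.

\emph{Step 2: The blocks.}
By \eqref{br}, the vector fields in $(V_i\oplus\h_i\oplus\z_i)^*$ span an involutive distribution. Let $L_i$ be its leaf through $u_0$. It is complete, and the compact group $H_i$ acts freely on it. Put
\[
S_i=L_i/H_i,\qquad E_i=L_i\times_{H_i}V_i .
\]
The restrictions of $\theta_i$, $\gamma_i$ and $\varphi$ to $L_i$ induce a form $\theta_i$, a connection $\nabla^i$ and a $\z_i$-valued form $\sigma_i$ on $S_i$. Equations \eqref{e1} and \eqref{e2} restrict to \eqref{bl}. So $S_i$ is a complete block.

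\emph{Step 3: Commuting flows.}
Let $\Gamma_i$ be the group of diffeomorphisms of $P$ generated by the flows of $(V_i\oplus\h_i\oplus\z_i)^*$. Then $L_i=\Gamma_iu_0$. For $i\ne j$, the groups $\Gamma_i$ and $\Gamma_j$ commute, by \eqref{br}, \eqref{d1} and \eqref{d2}. With $L=\prod L_i$, we can therefore define
\[
\Psi:L\times G\to P,\qquad \Psi(f_1u_0,\dots,f_ru_0,q)=(f_1\cdots f_ru_0)\,q\qquad(f_i\in\Gamma_i).
\]
Indeed, moving $f_i$ to the right shows that the value depends on $f_i$ only through $f_iu_0$. The map $\Psi$ is smooth, as one sees in charts of the $L_i$ given by the flows.

For $U\in V_i\oplus\h_i\oplus\z_i$, the differential of $\Psi$ sends the field $U^*$ on $L_i$ to $q_*U^*$. It sends the left-invariant field $X$ on $G$ to $X^*$. So \eqref{act} gives
\begin{equation}\label{pb}
\Psi^*\varphi=\Ad(q^{-1})\sum_i\sigma_i+q^{-1}dq,\qquad \Psi^*\theta_i=\rho_i(q)^{-1}\theta_i,\qquad \Psi^*\gamma_i=\gamma_i .
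\end{equation}
The map $\Psi$ is $\prod H_i$-equivariant, so it induces a submersion $\psi:S\times G\to M$. By \eqref{pb}, the pull-back under $\psi$ of $(TM,g,D^\circ)$ with its soldering form is the triple $(\E,\nabla,\vartheta)$ defined by \eqref{forms} and \eqref{conn}. In particular, the components of the fibres of $\psi$ are the orbits of $Z\times K$.

\emph{Step 4: The fibres are connected.}
The frame of $P$ formed by the fields $X^*,A^*,y^*$ lifts to complete vector fields on $L\times G$. The lifts are, respectively, the left-invariant field $X$, the field $A^*$ on $L_i$, and the field $(\rho_i(q)y)^*$ on $L_i$. The last is complete because $q$ is constant along it.

The flows of these lifts trivialise $\Psi$ over a neighbourhood of every point of the connected manifold $P$. So $\Psi$ is a surjective fibre bundle, and $L\times G\to M$ is a fibration. Its total space is connected and its base is simply connected, so its fibres are connected. The same is then true of $\psi$.

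Thus $M=(S\times F)/Z$ is a smooth quotient, and $D^\circ$ is the connection of Proposition \ref{constr}(i). The forms $a_i$ are $K$-invariant. The forms $c_i$ are $H_i$-invariant, hence parallel on $E_i$. So $(M,g,D^\circ+\beta)$ is a standard space.

\emph{Step 5: The local statement.}
For an arbitrary geometry, restrict to a simply connected neighbourhood of a point. Section \ref{alg} and Proposition \ref{eqs} do not need completeness. In Steps 2 and 3, take $H_i$-invariant local leaves and flows for small times. Then $\Psi$ is defined near $(u_0,\dots,u_0,e)$ and still satisfies \eqref{pb}. This identifies a neighbourhood of the point with a local standard space. \qed

\section{Skew-symmetric torsion and the proof of Theorem \ref{t2}}\label{skew}

By \eqref{tor}, a standard space has skew-symmetric torsion if and only if $\g=\kk\oplus\m$ is naturally reductive and
\begin{equation}\label{sk}
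a_i(x)J_i-\rho_i(x)=\sum_a\langle\zeta_i(I_a)_\m,x\rangle I_a\qquad(x\in\m,\ 1\le i\le r).
\end{equation}
The first term is present only when $\F_i=\C$. In particular, \eqref{sk} forces $\lambda_i=0$.

Assume that $\g=\kk\oplus\m$ is naturally reductive and that $\kk$ acts faithfully on $\m$. By Kostant's theorem \cite{Ko}, the ideal $\g'=\m+[\m,\m]$ has a unique invariant non-degenerate symmetric form $Q$ which extends the inner product of $\m$ and satisfies $Q(\m,\kk\cap\g')=0$. By uniqueness $Q$ is also $\kk$-invariant, hence $\g$-invariant.

\begin{lemma}\label{kos}
Let $\rho:\g\to\spo=\IM\HH$ be an epimorphism with $\rho(\m)\ne0$. There is exactly one map $\zeta:\IM\HH\to\g$ satisfying \eqref{d1} and \eqref{sk}. It is injective, and $\rho\circ\zeta=\nu(\rho)\,\mathrm{id}$ for some $\nu(\rho)\in\R$.
\end{lemma}
\begin{proof}
Let $\g$ act on $\IM\HH$ through $\ad\circ\rho$. This module is absolutely irreducible, and \eqref{d1} says that $\zeta$ is equivariant. Define $\zeta:\IM\HH\to\g'$ by
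\[
Q(\zeta(I),X)=-\langle I,\rho(X)\rangle\qquad(X\in\g').
\]
This map is equivariant, non-zero and satisfies \eqref{sk}. By Schur's lemma it is injective and $\rho\circ\zeta$ is scalar. The image of the difference of two solutions is an ideal of $\g$ contained in $\kk$. Such an ideal acts trivially on $\m$, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $\tau$ be a $3$-form. In the notation of Lemma \ref{dec}, this gives $A_i(x)=\sum_a\langle x_{i,a},x\rangle I_a$. By Remark \ref{split}, every $V_i$ with $A_i=0$ splits off. By Proposition \ref{cubic}, the resulting factors are of type (i) or (ii). Here we use that a contorsion satisfying the Jacobi identity annihilates itself, so that the torsion is parallel for $\nabla^g$.

What remains is a standard space in which every $A_i\neq0$. Its fibre is naturally reductive, and is almost effective by Lemma \ref{dec}(iii). No $\F_i$ equals $\R$, and no $\zeta_i$ is zero.

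Suppose that $\F_i=\C$. Then $\rho_i=0$, so \eqref{d1} says that $\zeta_i(J_i)$ is central. Equation \eqref{sk} determines $a_i$. The block has one-dimensional fibres over a K\"ahler base, with curvature the K\"ahler form, so it is Sasakian.

Suppose that $\F_i=\HH$. If $A_i(\m)$ were contained in a line $\R I$, then $I$ would annihilate $\tau$, contradicting Lemma \ref{dec}(iv). So the subalgebra $\rho_i(\g)\subseteq\spo$ has dimension at least $2$, and is all of $\spo$. By Lemma \ref{kos}, $\zeta_i$ is determined by $\rho_i$, and the block is $3$-Sasakian with constant $\nu(\rho_i)$.

Conversely, choose central elements and epimorphisms. Define the $a_i$ by \eqref{sk}, and the quaternionic $\zeta_i$ by Lemma \ref{kos}. It remains to decide when $\rho_j\circ\zeta_i=0$ for $i\neq j$.
\begin{itemize}
\item If $\F_j=\C$, this holds because $\rho_j=0$.
\item If $\F_j=\HH$ and $\F_i=\C$, it holds because $\spo$ has trivial centre.
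\item If both are quaternionic and $\ker\rho_i\ne\ker\rho_j$, it holds by Schur's lemma.
\item If $\ker\rho_i=\ker\rho_j$, the two epimorphisms differ by a rotation. The condition is then $\nu(\rho_i)=0$.
\end{itemize}
This is the restriction stated in the theorem. Proposition \ref{constr} and its local form complete the proof.
\end{proof}

\section{Homogeneous models and the proof of Theorem \ref{t3}}\label{ein}

\subsection{Proof of part (i)}
The statement is local. A nearly K\"ahler or nearly parallel factor has the same torsion as a suitably scaled round sphere $G_2/SU(3)$ or $Spin(7)/G_2$. It also has the same Ricci tensor, because the two curvature tensors differ by an element of $\K(\mathfrak{su}(3))$ or $\K(\g_2)$, and these are Ricci-flat. So we may work in the setting of Section \ref{main}.

We replace each function $W_i$ by a constant $\bar W_i$. If $\lambda_i\ne0$, put $\bar W_i=0$. In this case $\nu_i=0$, as one sees by applying $\rho_i$ to \eqref{d1}. If $\lambda_i=0$, let $\bar W_i$ be the average of $W_i(u_0)$ over $H_i$, or over $H_i\times Sp(1)$ when $\F_i=\HH$. These groups fix $\rho_i\circ\xi_i$. So in all cases $\bar W_i$ is invariant under $\h_i$ and $\rho_i(\g)$, and $\bar R_i=\bar W_i+\rho_i\circ\xi_i$ satisfies the Bianchi identity.

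With $\bar W_i$ in place of $W_i$, equations \eqref{e1}--\eqref{e3} have constant coefficients. They are consistent with $d^2=0$:
\begin{itemize}
\item for $\varphi$, by the Jacobi identity in $\g$, by \eqref{equiv}, and by the $\h_i$-invariance of $\xi_i$;
\item for $\theta_i$, because $\rho_i$ is a morphism, by \eqref{d2}, and by the Bianchi identity for $\bar R_i$;
\item for $\gamma_i$, by the invariance of $\bar W_i$.
\end{itemize}
They are therefore the Maurer--Cartan equations of a Lie algebra $\hat\g=\h\oplus V$. They have the form \eqref{se}, with torsion $\tau^\circ$ and constant curvature. Replacing $\varpi$ by $\varpi+\beta(\theta)$ gives torsion $\tau$, and the curvature remains constant. So the local quotient of the corresponding Lie group by $\h$ is an Ambrose--Singer space with torsion $\tau$.

For a connection with parallel torsion, the Riemann tensor differs from the curvature of the connection by a universal quadratic expression in the torsion. Hence the Riemann tensor of $g$ at $u\in P$ differs from that of the model by $\sum_i(R_i(u)-\bar R_i)$.

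Suppose that $g$ is Einstein. Then the Ricci tensor of each $R_i(u)$ is independent of $u$. It is therefore $H_i$-invariant, hence a multiple of the identity. If $\lambda_i=0$, averaging does not change it. If $\lambda_i\ne0$, then \eqref{e3} and \eqref{act} show that moving from $u$ to $uq$ multiplies the scalar curvature of $R_i$ by $|\rho_i(q)|^2$, so this Ricci tensor is zero. In both cases $R_i(u)-\bar R_i$ is Ricci-flat. So the model is Einstein with the same constant. \qed

\subsection{Proof of part (ii)}
We need three results on homogeneous spaces.

\begin{fct}\label{hom}
\leavevmode
\begin{itemize}
\item[(i)] A locally homogeneous space with non-positive Ricci curvature is locally isometric to a homogeneous space {\rm (Spiro \cite{Sp})}.
\item[(ii)] A connected, unimodular, transitive group of isometries of a manifold with negative Ricci curvature is semisimple {\rm (Dotti \cite{Do})}.
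\item[(iii)] A homogeneous Einstein manifold with negative scalar curvature is diffeomorphic to a Euclidean space {\rm (B\"ohm--Lafuente \cite{BL})}.
\end{itemize}
\end{fct}

The $1$-form $t(v)=\Tr T(v,\cdot)$ is $D$-parallel, so its dual vector field has divergence $|t|^2$. As $M$ is compact, $t=0$. There are no nearly K\"ahler or nearly parallel factors, since these have positive scalar curvature. In the Lie algebra $\hat\g$ of the Einstein model, $\Tr\ad$ vanishes on $\h$ and equals $-t$ on $V$. So $\hat\g$ is unimodular.

By Fact \ref{hom}(i), the model is locally isometric to a simply connected homogeneous space $M'$. Local Killing fields extend to $M'$ \cite{No}, so $\hat\g$ generates a transitive group of isometries. Let $G'$ be its closure in the isometry group. The derived algebra of $\mathrm{Lie}(G')$ is contained in $\hat\g$. Hence $\det\Ad=1$ on a dense subgroup, and $G'$ is unimodular. By Fact \ref{hom}(ii), $G'$ is semisimple, so its Lie algebra is $\hat\g$.

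The centre of $G'$ is discrete and acts freely and properly on $M'$, with homogeneous quotient. Applying Fact \ref{hom}(iii) to this quotient shows that the centre is trivial and that the isotropy group is a maximal compact subgroup. So $M'$ is a symmetric space of non-compact type, with isotropy algebra $\h$.

The Riemann tensor of $M'$ thus lies in $\K(\h)$, and it is Einstein with non-zero constant. By Lemma \ref{cas}(i), the contorsion $\eta$ of $\tau$ takes values in $\h$. It therefore annihilates $\tau$, and on $M$ we obtain
\[
\nabla^gT=DT-\eta\cdot T=0 .
\]

Finally, apply Lemma \ref{cas} to the holonomy algebra and the Riemann tensor of $g$. There is no flat de Rham factor, so $\eta$ maps the tangent space of each factor into the holonomy algebra of that factor. If $\eta$ is non-zero on a factor, it is there the bracket of a compact simple group $U$, and the holonomy representation is the adjoint representation of $U$.

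If $U$ has rank $1$, the factor is an Einstein $3$-manifold, hence is the hyperbolic space $SL(2,\C)/SU(2)$. If the rank is larger, the factor is symmetric by the Berger--Simons theorem \cite{Si}. By Fact \ref{class}(i), an invariant element of $\K(\mathfrak u)$ is determined by its scalar curvature. So the factor is $U^\C/U$, and on it $T$ is a multiple of the Cartan $3$-form. \qed

\begin{thebibliography}{99}
\bibitem{AD} I. Agricola, G. Dileo, \emph{Generalizations of 3-Sasakian manifolds and skew torsion}, Adv. Geom. 20 (2020), 331--374.
\bibitem{AFF} I. Agricola, A. C. Ferreira, T. Friedrich, \emph{The classification of naturally reductive homogeneous spaces in dimensions $n\le6$}, Differential Geom. Appl. 39 (2015), 59--92.
\bibitem{AS} W. Ambrose, I. M. Singer, \emph{On homogeneous Riemannian manifolds}, Duke Math. J. 25 (1958), 647--669.
\bibitem{Be} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.
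\bibitem{BL} C. B\"ohm, R. Lafuente, \emph{Non-compact Einstein manifolds with symmetry}, J. Amer. Math. Soc. 36 (2023), 591--651.
\bibitem{CMS} R. Cleyton, A. Moroianu, U. Semmelmann, \emph{Metric connections with parallel skew-symmetric torsion}, Adv. Math. 378 (2021), 107519.
\bibitem{CS} R. Cleyton, A. Swann, \emph{Einstein metrics via intrinsic or parallel torsion}, Math. Z. 247 (2004), 513--528.
\bibitem{Do} I. Dotti Miatello, \emph{Transitive group actions and Ricci curvature properties}, Michigan Math. J. 35 (1988), 427--434.
\bibitem{Ko} B. Kostant, \emph{On differential geometry and homogeneous spaces II}, Proc. Nat. Acad. Sci. USA 42 (1956), 354--357.
\bibitem{MP} A. Moroianu, M. Pilca, \emph{Metric connections with parallel twistor-free torsion}, Internat. J. Math. 32 (2021).
\bibitem{MS1} A. Moroianu, P. Schwahn, \emph{Submersion constructions for geometries with parallel skew torsion}, preprint, 2024.
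\bibitem{MS2} A. Moroianu, P. Schwahn, \emph{Geometries with parallel, skew-symmetric and closed torsion}, arXiv:2605.13227.
\bibitem{MN} T. Murphy, P.-A. Nagy, \emph{3-symmetric spaces, Ricci solitons, and homogeneous structures}, arXiv preprint, January 2025.
\bibitem{Na} P.-A. Nagy, \emph{Nearly K\"ahler geometry and Riemannian foliations}, Asian J. Math. 6 (2002), 481--504.
\bibitem{Ni} L. Ni, \emph{Hermitian connections and holonomy with parallel torsions}, arXiv:2611.28243.
\bibitem{No} K. Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of Math. 72 (1960), 105--120.
\bibitem{Si} J. Simons, \emph{On the transitivity of holonomy systems}, Ann. of Math. 76 (1962), 213--234.
\bibitem{Sp} A. Spiro, \emph{A remark on locally homogeneous Riemannian spaces}, Results Math. 24 (1993), 318--325.
\bibitem{St} R. Storm, \emph{Structure theory of naturally reductive spaces}, Differential Geom. Appl. 64 (2019), 174--200.
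\end{thebibliography}
\end{document}
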